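# The planar Potts model near its first-order transition. From the correlation length to the width of the wetting layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q>4$, the Potts and random-cluster models on $\mathbb Z^2$ have a discontinuous transition at which the correlation length stays finite. We determine how the correlation length approaches its limit. For every real $q>4$, its inverse has a singularity of exponent $2/3$. The amplitude is given by the first zero of the Airy function, the latent heat and the variance of the order–disorder interface. The surface tension between two ordered phases has the same singularity. We also prove that the width of the wetting layer diverges with exponent $-1/3$, and we identify the constant.

## 1. Introduction

### 1.1. The model and the physical picture

The $q$-state Potts model gives a colouring $\sigma$ the weight $\exp(\beta\sum_{x\sim y}\mathbf 1_{\sigma_x=\sigma_y})$. For $q>4$, its ordered phases coexist with a disordered phase at $\beta_c=\log(1+\sqrt q)$. When $\beta$ is slightly larger than $\beta_c$, two ordered phases are expected to be separated by a film of the disordered phase. This film is unstable, so it pays a price proportional to its area, while its two boundaries gain entropy by moving apart. Effective interface models predict a width of order $|\beta-\beta_c|^{-1/3}$ and a cost of order $|\beta-\beta_c|^{2/3}$ per unit length. The phenomenon is called interfacial adsorption, or critical prewetting.

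We fix a real $q>4$ and use the random-cluster representation. For a finite subgraph $G$ of $\mathbb Z^2$ and a *field* $U\in\mathbb R^{E(G)}$, set
$$
\phi_{G,U}(\omega)=\frac{q^{k(\omega)-|V(G)|}}{\Xi_U(G)}\prod_{e\in E(G)}\big(\sqrt q\,e^{U_e}\big)^{\omega_e},\qquad \omega\in\{0,1\}^{E(G)},
$$
where $k(\omega)$ is the number of clusters and $\Xi_U(G)$ is the normalization. A constant field $u$ corresponds to $e^\beta-1=\sqrt q\,e^u$. Planar duality changes $u$ into $-u$. For $u\le0$, let $\phi_u$ be the limit of $\phi_{G,u}$ as $G\uparrow\mathbb Z^2$. Under duality, the film becomes a long cluster of $\phi_u$.

### 1.2. Correlation length and discontinuous transition

We use two known theorems. First, the transition is at $u=0$ [BD]. Thus, for $u<0$, the probability that the centre of a wired box is connected to its boundary tends to $0$ as the box grows.

Second, the transition is discontinuous [DGHMT, RS]. Let $\rho(u)=\phi_u(\omega_e)$ for $u\le0$ and $\rho(u)=1-\rho(-u)$ for $u>0$. Put $\rho_0=\rho(0)$ and $\rho_1=1-\rho_0$, and let $\mathcal C_x$ be the cluster of $x$. Then
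$$
\ell:=\rho_1-\rho_0>0,\qquad \phi_0(\operatorname{diam}\mathcal C_0\ge r)\le Ce^{-cr}.\tag{1.1}
$$
Hence the inverse correlation length
$$
m(u)=-\lim_{n\to\infty}\frac1n\log\phi_u(0\leftrightarrow ne_1),\qquad u\le0,
$$
which exists by the FKG inequality, satisfies $m(u)\ge m(0)>0$.

### 1.3. Main results

There are three theorems. The first two describe the singularity at the transition, and the third concerns the geometry of the layer. Let $a_1\approx-2.338$ be the largest zero of the Airy function. Let $\chi\in(0,\infty)$ be the variance per unit length of the order–disorder interface at $u=0$, defined in (2.10).

**Theorem A (Correlation length asymptotics).** *For every $q>4$,*
$$
\lim_{\varepsilon\downarrow0}\frac{m(-\varepsilon)-m(0)}{\varepsilon^{2/3}}=|a_1|\,\chi^{1/3}(2\ell)^{2/3}.
$$

For integer $q$ and $\beta<\beta_c$, let $\xi(\beta)$ be the correlation length of the Potts model along an axis. For $\beta>\beta_c$, let $\tau_{\rm oo}(\beta)=-\lim n^{-1}\log(Z_n^{12}/Z_n^{11})$ be its surface tension. Here $Z_n^{ab}$ is the partition function of a square of side $n$, with colour $a$ on the upper half of the boundary and colour $b$ on the lower half. The latent heat per site is $\mathcal L=2\ell(1+q^{-1/2})$.

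**Theorem B (Potts model).** *For every integer $q\ge5$, both $1/\xi(\beta)$ as $\beta\uparrow\beta_c$ and $\tau_{\rm oo}(\beta)$ as $\beta\downarrow\beta_c$ are equal to*
$$
m(0)+(1+o(1))\,|a_1|\,\chi^{1/3}\big(\mathcal L\,|\beta-\beta_c|\big)^{2/3}.
$$

A strip of the wired phase with length $n$ and width $W$ carries $2\ell nW$ extra open edges. We therefore define the width of a long cluster by its net adsorption:
$$
W_n(u)=\frac1{2\ell n}\sum_e\big[\phi_u(\omega_e\mid0\leftrightarrow ne_1)-\phi_u(\omega_e)\big].
$$

**Theorem C (Width of the layer).** *For every $q>4$, as $\varepsilon\downarrow0$, both $\liminf_nW_n(-\varepsilon)$ and $\limsup_nW_n(-\varepsilon)$ are equivalent to*
$$
\frac23\,|a_1|\Big(\frac{\chi}{2\ell\varepsilon}\Big)^{1/3}.
$$
*Moreover, for small $\varepsilon$ and $n\ge n_0(\varepsilon)$,*
$$
c\,n\,\varepsilon^{-1/3}\le\phi_{-\varepsilon}\big[\,|\mathcal C_0|\;\big|\;0\leftrightarrow ne_1\big]\le C\,n\,\varepsilon^{-1/3}.
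$$

**Remark 1.1.** The length $n$ tends to infinity before $\varepsilon$ tends to $0$, and $q$ need not be large. We treat only the direction of the axes. The constant $\chi$ is a ratio of two convergent series, and we do not compute it in closed form.

### 1.4. Relation to previous work

The order of the transition was predicted by Baxter [Ba] and proved in [DGHMT]. The correlation length at $\beta_c$ is computed in [BW, DGHMT]. For fixed $u<0$, long clusters are described by the Ornstein–Zernike theory of [CIV], which is not uniform as $u\uparrow0$.

At $\beta_c$ itself, wetting by the disordered phase was studied in [BL, Sc] and, for large $q$, in [MMRS]. The closest rigorous results are those of Dober, Glazman and Ott [DGO]. For all $q>4$, they prove that the order–disorder interface converges to a Brownian bridge, and that the boundaries of the film converge to two non-intersecting Brownian paths. Our Proposition 2.4 and the identity $m(0)=2\tau$ below are versions of facts known from their work. We prove them by a different route, in the form that we need.

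Away from $\beta_c$, interfacial adsorption has been studied numerically and heuristically [SH, SHK, CISS]. Prewetting has been established for effective interfaces [AS, HV, ISV], and for the Ising model along a wall in a field inversely proportional to the size of the box [IOSV]. Airy zeros also appear in the McCoy–Wu description of the Ising model in a weak field [MW]. We know of no earlier proof of the exponents $2/3$ and $-1/3$ for the Potts model, for any $q$.

Our strategy comes from the work of Carmona, Nguyen and Pétrélis [CNP] on polymer collapse. They rewrite a partition function in terms of an auxiliary random walk penalized by $\varepsilon$ times its area. They then cut the walk into blocks of length $T\varepsilon^{-2/3}$, as in [HHK], and read off an Airy constant.

To apply this to the Potts model, we must first produce the walk. No cluster expansion is available, and the two boundaries of the film attract each other. We remove the attraction with a correlation inequality in the spirit of [Sc]. It bounds the film by two *independent* interfaces, which may cross at an arbitrarily large price per unit area. We also use the orientation of loops from [BKW], chessboard estimates [FILS], a positive expansion of contour weights as in [DKS], and an insertion argument going back to Kesten [Ke].

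## 2. Preparation: contours and the auxiliary walk

Section 2.1 collects estimates in the pure phases. Section 2.2 writes the probability of a contour as a product of almost local weights. Section 2.3 states three propositions on interfaces, whose proofs are postponed to Sections 5–7. Section 2.4 defines the auxiliary walk.

Distances are in the supremum norm. The constants $c,C>0$ depend only on $q$, unless stated otherwise. We freely use the FKG inequality, the domain Markov property, duality, and monotonicity in the graph, the field and the boundary condition [Gr]. For infinite $G$ and $U\le0$, the measure $\phi_{G,U}$ is defined as an increasing limit.

### 2.1. Estimates in the pure phases

Let $u\le0$. Supermultiplicativity and reflection symmetry give
$$
\phi_u(0\leftrightarrow x)\le e^{-m(u)|x|}.\tag{2.1}
$$
Applying FKG to translates of a finite-volume connection event, we find for each $\eta>0$ constants $r,c'>0$ such that
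$$
\phi_{G,u}(0\leftrightarrow ne_1)\ge c'e^{-(m(u)+\eta)n}\quad\text{whenever }G\supset[0,n]\times[-r,r].\tag{2.2}
$$
Revealing clusters one at a time gives, for vertices $x_i$ and sets $Y_i$,
$$
\phi_{G,u}(\text{the }\mathcal C_{x_i}\text{ are distinct and }x_i\leftrightarrow Y_i\text{ for all }i)\le\prod_i\phi_0(x_i\leftrightarrow Y_i).\tag{2.3}
$$

**Lemma 2.1.** *There is $c_0>0$ such that the following hold.*

1. *If $U,U'\le0$, and $(G,U)$ and $(G',U')$ coincide within distance $r$ of $e$, then $|\phi_{G,U}(\omega_e)-\phi_{G',U'}(\omega_e)|\le Ce^{-cr}$.*
2. *Let $P$ be a random-cluster measure on the box of radius $r$ around $e$, with constant field $u\ne0$ and any boundary condition. Then $u\,(P(\omega_e)-\rho(u))\le C|u|e^{-cr}$.*
3. *Suppose that $|U|\le\eta\le1$, and that the sum of $|U_e|$ over any vertical strip of unit width is at most $c_0$. If $G$ contains the box of radius $r$ around $e$, then $|\phi_{G,U}(\omega_e)-\rho_0|\le C(e^{-cr}+\sqrt\eta)$.*

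*Proof.* Let $G_r$ be the part of $G$ within distance $r$ of $e$. Conditioning on the clusters that touch the boundary of this box gives
$$
0\le\phi_{G,U}(\omega_e)-\phi_{G_r,U}(\omega_e)\le\sum_{x\in e}\phi_{G,U}(\operatorname{diam}\mathcal C_x\ge r-2).\tag{2.4}
$$
Together with (1.1), this proves (1). For $u<0$, part (2) follows from (1), since $P$ dominates the free measure. For $u>0$ it follows by duality.

For (3), let $\mathsf C$ be a connected subgraph containing $x$, and let $F=\exp\sum_e|U_e|\omega_e$. Then
$$
\frac{\phi_{G,|U|}(\mathcal C_x=\mathsf C)}{\phi_{G,0}(\mathcal C_x=\mathsf C)}=e^{\sum_{e\in\mathsf C}|U_e|}\,\frac{\phi_{G\setminus\mathsf C,0}[F]}{\phi_{G,0}[F]}\le e^{c_0(1+\operatorname{diam}\mathsf C)}.
$$
For small $c_0$, the right side of (2.4) is therefore still at most $Ce^{-cr}$. Apply (2.4) with the radius $r'=\min(r,\eta^{-1/4})$. In $G_{r'}$, removing the field changes probabilities by at most $C\eta r'^2\le C\sqrt\eta$. We conclude with (1). ∎

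### 2.2. Contours and their weights

A *cell* is a vertex, an edge or a face of $\mathbb Z^2$. We draw each cell as the closed square of side $1/2$ with the same centre. These squares tile the plane. Their vertices are called *corners* and their sides *segments*. Each segment separates two incident cells, and we orient it so that the cell of lower dimension is on its right. Thus the lines $y\in\mathbb Z+\frac14$ point right, the lines $y\in\mathbb Z-\frac14$ point left, the lines $x\in\mathbb Z+\frac14$ point down, and the lines $x\in\mathbb Z-\frac14$ point up.

A *profile* is a set $A$ of cells that contains the edges of its faces and the endpoints of its edges. We identify it with the union of its squares. The cells on the right of an oriented self-avoiding cycle or bi-infinite path form a profile. The *loops* of $\omega$ are the boundary curves of the profile made of all vertices and all open edges. Every corner lies on exactly one loop. We write $|\gamma|$ for the number of corners of a path $\gamma$, and we say that $\gamma$ *occurs* if it is a loop of $\omega$.

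Let $G(A)$ be the graph induced by the vertices outside $A$. Let $G^*(A)$ be the dual graph induced by the faces of $A$. Suppose that $A$ has a single boundary curve $\gamma$, and let $\omega_A$ be the configuration whose open edges are those of $A$. The configurations in which $\gamma$ occurs are obtained from $\omega_A$ by opening edges of $G(A)$ and closing edges dual to those of $G^*(A)$. By Euler's formula, their total weight in a finite volume is
$$
\operatorname{weight}(\omega_A)\;\Xi_U(G(A))\;\Xi_{-U}(G^*(A)),\tag{2.5}
$$
both graphs being restricted to that volume. In particular, given $\gamma$, the two sides are independent, with laws $\phi_{G(A),U}$ and, on the dual edges, $\phi_{G^*(A),-U}$.

For any profile $A$, define
$$
\psi(e,A)=\Big(\frac{\mathbf 1_{e\in A}}2-\sum_{x\in e}\frac{\mathbf 1_{x\in A}}4\Big)\log q+\int_{-\infty}^0\Big[\phi_{G(A),s}(\omega_e)+\phi_{G^*(A),s}(\omega_{e^*})-\rho(s)\Big]ds,
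$$
where an edge absent from a graph counts as closed. This vanishes when $A$ is empty or full. The integrand is $O(e^s)$, so Lemma 2.1(1) gives $|\psi|\le C$ and
$$
|\psi(e,A)-\psi(e,A')|\le Ce^{-cr}\quad\text{if }A=A'\text{ within distance }r\text{ of }e.\tag{2.6}
$$
Share $\psi(e,A)$ equally among the corners of $\partial A$ nearest to $e$, and let $\Psi(z,A)$ be the total received by the corner $z$. Then $\Psi$ is bounded, and it satisfies (2.6) with $z$ in place of $e$.

We have $\log\Xi_0(G)=\sum_e\int_{-\infty}^0\phi_{G,s}(\omega_e)\,ds$. Letting the volume grow in (2.5), we obtain, for a finite profile $A$ bounded by one cycle $\gamma$,
$$
\phi_0(\gamma\text{ occurs})=q\exp\sum_{z\in\gamma}\Psi(z,A).\tag{2.7}
$$

Let $\Psi_0=\inf\Psi$. For integer $r\ge1$, let $\Psi_r(z,A)$ be the infimum of $\Psi(z,A')$ over the profiles $A'$ that agree with $A$ on the box $z+(-r,r)^2$. Put $w_0=e^{\Psi_0}$ and $w_r=e^{\Psi_r}-e^{\Psi_{r-1}}$. Then
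$$
e^{\Psi(z,A)}=\sum_{r\ge0}w_r(z,A),\qquad0\le w_r\le Ce^{-cr}.\tag{2.8}
$$
Here $w_0$ is a positive constant, and $w_r(z,A)$ depends only on $A$ in the box. These weights are invariant under the symmetries of $\mathbb Z^2$.

### 2.3. Bridges

A *bridge* of span $n$ and height $h\in\mathbb Z$ is an oriented self-avoiding path $\gamma$ from $(0,\frac14)$ to $(n,h+\frac14)$ whose other points lie in $0<x<n$. Extended by two horizontal half-lines, it bounds a profile $A$ lying below it.

A *marked bridge* $\Gamma$ is a bridge with an integer $r_z\ge0$ at each corner $z$, such that each box $z+(-r_z,r_z)^2$ lies in $0<x<n$. Its weight and its size are
$$
w(\Gamma)=\prod_{z\in\gamma}w_{r_z}(z,A),\qquad\|\Gamma\|=\sum_{z\in\gamma}(1+r_z).
$$
We write $w(\gamma)$ for the sum of $w(\Gamma)$ over all markings of $\gamma$. Given $\gamma$, the marks are independent under these weights, and they have uniform exponential tails.

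A *cut line* is a line $x=j\in\{1,\dots,n-1\}$ that is crossed once by $\gamma$ and meets no box. A marked bridge without cut lines is *irreducible*. Every marked bridge is in a unique way a concatenation of irreducible ones, and weights multiply under concatenation. So the total weight $B_n$ in span $n$ is supermultiplicative. We set $\tau=-\lim n^{-1}\log B_n$, and then $B_n\le e^{-\tau n}$.

An *$R$-crossing* of a path is a subpath that joins the two sides of a slab $iR\le x\le(i+1)R$ through its interior.

**Proposition 2.2 (Long and folded bridges).**

1. *The marked bridges of size at least $L$ have total weight at most $Ce^{-cL}$. In particular, $0<\tau<\infty$.*
2. *For every $\kappa$ there is $R$ such that, for large $n$, the bridges of span $n$ with $|\gamma|\le\kappa n$ and at least $3n/(2R)$ $R$-crossings have total weight at most $e^{-3m(0)n/5}$.*

A *lower bridge* is the mirror image of a bridge in the horizontal axis. It has the same weight, and its profile lies above it. Take a lower bridge $\gamma_1$ and a bridge $\gamma_2$ of span $n$, with profiles $A_1$ and $A_2$. They are allowed to cross. Let $g(x)$ be the ordinate at which $\gamma_1$, read from the left, first reaches the abscissa $x$.

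For $K\ge1$, let the *tube* $\mathcal T$ be the set of edges whose lower or left endpoint $(x,y)$ satisfies $0\le x<n$ and $|y-g(x)|\le K\varepsilon^{-1/3}$. Define the area penalty
$$
\Pi(\gamma_1,\gamma_2)=\ell\varepsilon\,\big(|\mathcal T\cap A_1\cap A_2|+K\,|\mathcal T\setminus(A_1\cup A_2)|\big).
$$

**Proposition 2.3 (Decoupling).** *For every $K\ge1$ there is $C_K$ such that, for small $\varepsilon>0$,*
$$
-m(-\varepsilon)\le\limsup_{n\to\infty}\frac1n\log\Sigma_n,\qquad\Sigma_n:=\sum_{\gamma_1,\gamma_2}w(\gamma_1)w(\gamma_2)\,e^{C_K\varepsilon(|\gamma_1|+|\gamma_2|)-\Pi(\gamma_1,\gamma_2)}.
$$

**Proposition 2.4 (Renewal structure).** *The weights $w(\Gamma)e^{\tau\operatorname{span}(\Gamma)}$ define a probability law $\mathbf P$ on irreducible marked bridges. Under $\mathbf P$, the size has an exponential moment.*

We will also need to turn bridges into loops. Place a marked bridge $\Gamma_2$ above a marked lower bridge $\Gamma_1$ of the same span $n$, so that the two paths with their boxes are disjoint. Let $S$ and $S'$ be their vertical distances at the two ends. Join them along $x=-\frac14$ and $x=n+\frac14$, and give the new corners the mark $0$. The result is a marked clockwise cycle through $(-\frac14,-\frac14)$. By (2.7) and (2.8), this marking contributes at least
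$$
e^{-C(S+S')}\,w(\Gamma_1)\,w(\Gamma_2)\tag{2.9}
$$
to the $\phi_0$-probability that the cycle occurs. Distinct cycles through the same corner cannot occur together.

### 2.4. The auxiliary random walk

Reflection in a vertical line preserves $\mathbf P$ and changes the sign of the height. We define
$$
\chi=\frac{\mathbf E[\operatorname{height}^2]}{\mathbf E[\operatorname{span}]}.\tag{2.10}
$$
This is positive, because there are bridges of span $1$ and any height.

Build an infinite bridge and an independent infinite lower bridge from i.i.d. pieces of law $\mathbf P$. Their common cut lines split the pair into i.i.d. pieces. Let $\theta_i$ be the span of the $i$-th such piece, and let $L_i\ge\theta_i$ be its total size. Let $S_i\in\mathbb Z$ be the height of the bridge minus the height of the lower bridge at the end of this piece. We write $\mathbf E_s$ when $S_0=s$. A pair of marked bridges of span $n$ is an initial part of this process with probability $e^{2\tau n}w(\Gamma_1)w(\Gamma_2)$.

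**Lemma 2.5.** *The variable $L_1$ has an exponential moment. The increments of $S$ are centred, with variance $2\chi\,\mathbf E\theta_1$.*

*Proof.* Let $v_n=e^{\tau n}B_n$, with $v_0=1$. The span under $\mathbf P$ is aperiodic with exponential tails, so $v_n$ converges exponentially fast to a positive limit. So does $v_n^2$. The generating function $1-1/\sum_nv_n^2z^n$ of $\theta_1$ is therefore analytic at $z=1$, with value $1$. By Pringsheim's theorem, $\theta_1$ has an exponential moment.

If $L_1>t$, then either $\theta_1>\eta t$, or the first $\lfloor\eta t\rfloor$ irreducible pieces of one of the bridges have total size above $t/2$. For small $\eta$, both events are exponentially unlikely. The last claim follows from the symmetry of the heights given the spans, and from Wald's identity. ∎

## 3. The singularity of the correlation length

We prove Theorems A and B subject to Propositions 2.2–2.4. Section 3.1 treats the continuous problem, and Section 3.2 carries out the block argument. Throughout, we put
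$$
\delta=\varepsilon^{1/3},\qquad\lambda_*=|a_1|\chi^{1/3}(2\ell)^{2/3}.
$$

### 3.1. The continuous model

Let $B$ be a Brownian motion with generator $\chi\,d^2/dx^2$. The number $\lambda_*$ is the lowest eigenvalue of $-\chi\,d^2/dx^2+2\ell x$ on $(0,\infty)$, with Dirichlet condition at $0$. Put
$$
V_K(x)=2\ell\,\big(\min(x^+,K)+K\min(x^-,K)\big).
$$

**Lemma 3.1.**

1. *If $\lambda<\lambda_*$, there are $K,T$ such that $e^{\lambda T}\sup_xE_x\big[e^{-\int_0^TV_K(B_t)dt}\big]\le\frac14$.*
2. *If $\lambda>\lambda_*$, there is $T$ such that*
$$e^{\lambda T}\inf_{x\in[1,2]}E_x\Big[e^{-2\ell\int_0^TB_t\,dt};\ \min_{[0,T]}B>0,\ B_T\in(1,2)\Big]\ge4.$$

*Proof.* (1) Let $\lambda_K$ be the bottom of the spectrum of $-\chi\,d^2/dx^2+V_K$ on $\mathbb R$. We claim that $\liminf_K\lambda_K\ge\lambda_*$. Otherwise, along a sequence $K\to\infty$, there are normalized functions of energy at most some $\lambda'<\lambda_*$. They are bounded in $H^1$, and their mass outside $[-r,r]$ is $O(1/r)$ once $K\ge r$. A subsequence therefore converges in $L^2$ and weakly in $H^1$. The limit vanishes on $(-\infty,0]$ and has energy at most $\lambda'$ in the potential $2\ell x$, which is impossible.

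Choose $K$ with $\lambda_K>\lambda$. The event $|B_T-x|>T^2$ has probability at most $Ce^{-cT^3}$. On its complement, the Markov property at time $1$ and the $L^2$ bound on the semigroup give a contribution of at most $CTe^{-\lambda_K(T-1)}$. Take $T$ large.

(2) By the eigenfunction expansion, $e^{\lambda_*T}$ times the expectation converges to $f_1(x)\int_1^2f_1$, uniformly on $[1,2]$. Here $f_1>0$ is the normalized ground state. ∎

### 3.2. Proof of Theorem A (Correlation length asymptotics)

We show that
$$
m(-\varepsilon)=2\tau+(\lambda_*+o(1))\,\delta^2.\tag{3.1}
$$
This is enough. Indeed, $m(u)=\inf_{n,G}\big(-n^{-1}\log\phi_{G,u}(0\leftrightarrow ne_1)\big)$, with $G$ finite. So $m$ is upper semicontinuous as well as non-increasing, and
$$
\lim_{\varepsilon\downarrow0}m(-\varepsilon)=m(0).\tag{3.2}
$$
Thus (3.1) also gives $m(0)=2\tau$.

A *block* consists of $k=\lfloor T\delta^{-2}/\mathbf E\theta_1\rfloor$ steps of $S$. By Lemma 2.5 and Donsker's theorem, on one block the walk $\delta S$, run with the clock $\delta^2\sum\theta_i$, converges to $B$ on $[0,T]$. Also, $\varepsilon\sum_{i\le k}L_i^2$ and $\delta\max_{i\le k}L_i$ tend to $0$ in probability.

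**Lower bound.** Fix $0<\lambda<\lambda_*$, and take $K,T$ from Lemma 3.1(1). Within the $i$-th piece, each path stays at vertical distance at most $L_i$ from its starting height. Each site carries two edges. After increasing $C_K$, the piece therefore contributes to $\Pi$ at least
$$
\Pi_i=\big(\delta^2\theta_iV_K(\delta S_{i-1})-C_K\varepsilon L_i^2\big)^+ .
$$
Set $Y_i=\lambda\delta^2\theta_i+C_K\varepsilon L_i-\Pi_i$. Then
$$
\sum_{n\ge1}e^{(2\tau+\lambda\delta^2)n}\,\Sigma_n\le\sum_{j\ge1}\mathbf E_0\big[e^{Y_1+\dots+Y_j}\big].\tag{3.3}
$$

Since $Y_i\le(\lambda+C_K)\delta^2L_i$, the variables $e^{Y_1+\dots+Y_j}$ with $j\le k$ are bounded in $L^2$, uniformly in $S_0$ and in small $\varepsilon$. Since $V_K$ is bounded and Lipschitz, the convergence of the block expectation is uniform in $S_0$. By Lemma 3.1(1), $\sup_s\mathbf E_s[e^{Y_1+\dots+Y_k}]\le\frac12$ for small $\varepsilon$.

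The Markov property at the ends of the blocks now shows that (3.3) is finite. By Proposition 2.3, $m(-\varepsilon)\ge2\tau+\lambda\delta^2$.

**Upper bound.** Let a cycle $\gamma$ bound a finite profile $A$, and put $\ell_\varepsilon=\rho_1-\rho(-\varepsilon)$. By Lemma 2.1(1), $\ell_\varepsilon\to\ell$. We claim that
$$
\phi_{-\varepsilon}(\gamma\text{ occurs})\ge\phi_0(\gamma\text{ occurs})\,e^{-\varepsilon\ell_\varepsilon|E(A)|-C\varepsilon|\gamma|}.\tag{3.4}
$$
In a finite volume $G$, the logarithmic derivative of this probability in $u$ is
$$
\sum_e\big[\phi_{G,u}(\omega_e\mid\gamma)-\phi_{G,u}(\omega_e)\big].
$$
The terms with $e\notin A$ are non-positive. For $e\in A$ and $u\le0$, monotonicity and Lemma 2.1(1), applied to $G^*(A)$, give $\phi_{G,u}(\omega_e\mid\gamma)\le\rho_1+Ce^{-c\,d(e,\gamma)}$. Integrating over $u\in[-\varepsilon,0]$ and letting $G\uparrow\mathbb Z^2$ proves (3.4).

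Fix $\lambda>\lambda_*$, take $T$ from Lemma 3.1(2), and start from $S_0=\lceil1/\delta\rceil$. Call a block *good* if $S_{i-1}>3L_i$ at each of its steps, and $\delta S\in[1,2]$ at its end. A sequence of good blocks can be closed into a cycle as in (2.9). The enclosed profile has at most $\sum_i(2\theta_iS_{i-1}+CL_i^2)+C/\delta$ edges. If the cycle occurs and the total span is $n$, then the origin is connected to the line $x=n$.

Set $Y_i'=\lambda\delta^2\theta_i-2\ell_\varepsilon\varepsilon\,\theta_iS_{i-1}-C\varepsilon L_i^2$. By (2.9) and (3.4),
$$
\sum_ne^{(2\tau+\lambda\delta^2)n}\phi_{-\varepsilon}(0\leftrightarrow\{x=n\})\ge e^{-C/\delta}\sum_{j\ge1}\mathbf E_{S_0}\big[e^{Y'_1+\dots+Y'_{jk}};\ \text{the first $j$ blocks are good}\big].
$$
For small $\varepsilon$, the expectation over one good block is at least $2$ from every starting point in $[1/\delta,2/\delta]$. This follows from Donsker's theorem, the portmanteau theorem and Lemma 3.1(2). So the right side is infinite. By (2.1), the probability on the left is at most $Cne^{-m(-\varepsilon)n}$. Hence $m(-\varepsilon)\le2\tau+\lambda\delta^2$, and (3.1) follows. ∎

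### 3.3. Proof of Theorem B (Potts model)

For $u<0$, the truncated two-point function of the Potts model is a constant multiple of $\phi_u(0\leftrightarrow x)$. Thus $1/\xi=m(u)$.

For $u>0$, the ratio $Z^{12}_n/Z^{11}_n$ is the wired probability that no open path joins the two halves of the boundary. By duality, it is the free probability, in field $-u$, that the midpoints of the two vertical sides are connected. By (2.1) and (2.2), $\tau_{\rm oo}=m(-u)$.

Since $2\ell|u|\sim\mathcal L|\beta-\beta_c|$, both claims follow from Theorem A. ∎

## 4. Geometry of a long cluster

Theorem C is the derivative of Theorem A. In Section 4.1 we justify the differentiation subject to the following lemma, which is proved in Section 4.2. Write $E_n=\{0\leftrightarrow ne_1\}$ and $D_n=2\ell nW_n$.

**Lemma 4.1.** *For $u\in[-1,0]$, the function $\log\phi_u(E_n)$ is a primitive of $D_n(u)$, and*
$$
\tfrac12D_n(u)\le\phi_u\big[\,|\mathcal C_0|\;\big|\;E_n\big]\le C(1+D_n(u)).\tag{4.1}
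$$
*Moreover, $u\mapsto e^{Cu}(1+D_n(u))$ is non-decreasing, with $C$ independent of $n$.*

### 4.1. Proof of Theorem C (Width of the layer)

For $b>0$, the quantity $n^{-1}\int_{-b\varepsilon}^{-\varepsilon}D_n$ converges to $m(-b\varepsilon)-m(-\varepsilon)$. Put
$$
Q_b=\frac{m(-b\varepsilon)-m(-\varepsilon)}{(b-1)\varepsilon}.
$$
By the monotonicity in Lemma 4.1, for $0<b'<1<b<2$,
$$
e^{-C\varepsilon}Q_b\le\liminf_n\frac{D_n(-\varepsilon)}n\le\limsup_n\frac{D_n(-\varepsilon)}n\le e^{C\varepsilon}Q_{b'}.
$$
By Theorem A, $\varepsilon^{1/3}Q_b\to\lambda_*(b^{2/3}-1)/(b-1)$, and this tends to $\frac23\lambda_*$ as $b\to1$. Dividing by $2\ell$ gives the first claim. The second follows from (4.1). ∎

### 4.2. Proof of Lemma 4.1

It suffices to work in a large finite box $G$. Indeed, conditioning on $\mathcal C_0$ and using Lemma 2.1(1) bounds the terms of $D_n$ by $C_ne^{-c|e|}$, uniformly in $G$ and $u$. Together with (1.1), this allows us to pass to the limit. In $G$, the function $D_n$ is the derivative of $\log\phi_{G,u}(E_n)$.

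**Volume.** Given $\mathcal C_0$, an edge outside it has at most its unconditional probability of being open. This gives the first inequality in (4.1).

For the second, FKG provides a coupling $\omega\le\omega'$ of $\phi_{G,u}$ and $\phi_{G,u}(\cdot\mid E_n)$. The number $\Delta$ of edges on which they differ has mean $D_n$. The cluster of $0$ in $\omega'$ is a union of at most $1+\Delta$ clusters of $\omega$.

Fix a large $r_0$. Let $\mathcal B_M$ be the event that, for some $r\ge r_0$, some connected set of $M$ vertices containing $0$ meets $j=\lceil M/r^4\rceil$ clusters of $\omega$ of diameter at least $r$. Representatives of these clusters lie on a lattice path of length $2M$ from $0$. They can thus be chosen in at most $(CM/j)^{2j}$ ways. By (2.3),
$$
\phi_{G,u}(\mathcal B_M)\le\sum_{r\ge r_0}\big(Cr^8e^{-cr}\big)^{\lceil M/r^4\rceil}\le Ce^{-cM^{1/4}}.
$$
Suppose that the cluster of $0$ in $\omega'$ has $M$ vertices and that $\mathcal B_M$ fails. The clusters of $\omega$ of diameter at least $r_0$ then cover at most $M\sum_{r\ge r_0}(r+1)^2r^{-4}\le M/2$ of these vertices. So $M\le2r_0^2(1+\Delta)$. Taking expectations proves (4.1).

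**Monotonicity.** Decomposing $E_n$ according to $\mathcal C_0$ and discarding a variance, we get
$$
D_n'(u)\ge\sum_{\mathsf C}\phi_{G,u}(\mathcal C_0=\mathsf C\mid E_n)\;\partial_u^2\log\phi_{G,u}(\mathcal C_0=\mathsf C).
$$
The last factor equals $\sum_{e,e'}[\operatorname{Cov}_{G\setminus\mathsf C}-\operatorname{Cov}_G](\omega_e,\omega_{e'})$. Now
$$
\operatorname{Cov}_G(\omega_e,\omega_{e'})=\phi_{G,u}(\omega_{e'}=0)\,\big[\phi_{G,u}(\omega_e)-\phi_{G-e',u}(\omega_e)\big].
$$
By Lemma 2.1(1), each difference of covariances therefore decays exponentially both in $|e-e'|$ and in the distance from $\{e,e'\}$ to $\mathsf C$. Their sum is at least $-C|\mathsf C|$. With (4.1), this gives $D_n'\ge-C(1+D_n)$. ∎

## 5. Decoupling the two interfaces

This section proves Proposition 2.3. It does not use Propositions 2.2 or 2.4.

### 5.1. Setting

Fix $K$ and a small $\varepsilon$. Let $\Lambda$ be the graph induced on $[1,n-1]\times[-4H,4H]$. We write $a\lesssim b$ if $a\le e^{o(n,H)}b$, where the error does not depend on the bridges and $\lim_H\limsup_no(n,H)/n=0$.

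For $\zeta\subset\partial\Lambda$, let $k^\zeta(\omega)$ count the clusters that do not meet $\zeta$, and put
$$
Z_U^\zeta=\sum_\omega q^{k^\zeta(\omega)}\prod_{e\in\Lambda}(\sqrt q\,e^{U_e})^{\omega_e}.
$$
We use four sets: $0=\emptyset$, $1=\partial\Lambda$, ${\downarrow}=\partial\Lambda\cap\{y\le0\}$ and ${\uparrow}=\partial\Lambda\cap\{y\ge0\}$.

For $\downarrow$, extend $\omega$ outside $\Lambda$ by opening exactly the edges in $y\le0$. The unique infinite loop is then a bridge $\gamma_2$ of span $n$, extended horizontally. In the same way, $\uparrow$ defines a lower bridge $\gamma_1$. We write $Z^\zeta_U(\gamma_i)$ for the sum restricted to a given value of $\gamma_i$.

### 5.2. Proof of Proposition 2.3 (Decoupling)

**Step 1: confinement.** Consider a horizontal band of $\Lambda$ of height at least $H/3$, in which the field is $-\varepsilon$. Whatever the configuration outside, the probability that no open path crosses the band vertically is $\gtrsim1$.

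To see this, close the edges of the band within distance $H$ of its ends, and ask that no other vertex of its middle line be connected to distance $H/10$. By FKG this has probability at least $e^{-CH^2}(1-\pi_H)^n$, where $\pi_H\to0$ because the field is subcritical. The dual statement holds in a band with field $K\varepsilon$.

Apply (2.2) in $|y|\le H/2$, and place one such band on each side. With $\phi_{\Lambda,-\varepsilon}$-probability $\gtrsim e^{-m(-\varepsilon)n}$, the vertices $(1,0)$ and $(n-1,0)$ then lie in one cluster, which is contained in $|y|<H$. On this event $\gamma_1$ runs along the lower side of that cluster. Hence
$$
e^{-m(-\varepsilon)n}\lesssim\sum_{\gamma_1}\frac{Z^0_{-\varepsilon}(\gamma_1)}{Z^0_{-\varepsilon}}.\tag{5.1}
$$
The sum is over lower bridges in $|y|\le H$ whose occurrence forces these two vertices to be connected in $\Lambda$.

**Step 2: the correlation inequality.** Fix such a $\gamma_1$, and define two fields:
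$$
U^+_e=\begin{cases}K\varepsilon,&e\in A_1,\\-\varepsilon,&e\notin A_1,\end{cases}\qquad U^-_e=\begin{cases}-\varepsilon,&e\in A_1,\\K\varepsilon,&e\notin A_1.\end{cases}
$$
Let $\nu=k^\downarrow-k^1$. It counts the clusters that meet $\partial\Lambda$ but not $\downarrow$, so it is decreasing in $\omega$. Therefore
$$
F=q^{\nu}\exp\Big(-(K+1)\varepsilon\sum_{e\in A_1\cap\Lambda}\omega_e\Big)
$$
is decreasing as well.

When $\gamma_1$ occurs, the crossing cluster separates the upper boundary from the lower one. So $k^0-k^\uparrow=1+\nu$, and $F$ does not change if we open all edges outside $A_1$. The ratio $Z^0_{-\varepsilon}(\gamma_1)/Z^\uparrow_{U^+}(\gamma_1)$ is thus $q$ times the conditional mean of $F$ given $\gamma_1$, for the boundary condition $\uparrow$ and the field $U^+$.

By (2.5), this is also the mean of $F$ under the wired measure in field $K\varepsilon$, conditioned on all edges not dual to $G^*(A_1)$ being open. By FKG, removing this conditioning increases the mean. The unconditional mean is $Z^\downarrow_{U^-}/Z^1_{K\varepsilon}$, so
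$$
\frac{Z^0_{-\varepsilon}(\gamma_1)}{Z^\uparrow_{U^+}(\gamma_1)}\le q\,\frac{Z^\downarrow_{U^-}}{Z^1_{K\varepsilon}}.\tag{5.2}
$$

The field $U^-$ equals $-\varepsilon$ above height $2H$ and $K\varepsilon$ below height $-2H$. By Step 1, we may therefore restrict $Z^\downarrow_{U^-}$ to bridges $\gamma_2$ contained in $|y|\le3H$. Combining (5.1) and (5.2),
$$
e^{-m(-\varepsilon)n}\lesssim\sum_{\gamma_1,\gamma_2}\frac{Z^\uparrow_{U^+}(\gamma_1)\,Z^\downarrow_{U^-}(\gamma_2)}{Z^0_{-\varepsilon}\,Z^1_{K\varepsilon}}.\tag{5.3}
$$

**Step 3: removing the fields.** Put $f(u)=\int_0^u\rho$ and $J=|\gamma_1|+|\gamma_2|+H$. Sums below are over the edges of $\Lambda$. When a field $U$ is switched on linearly, the derivative of $\log Z$ is $\sum_eU_eP(\omega_e)$, where $P$ is the current measure. By monotonicity in the boundary condition,
$$
\log\frac{Z^0_{-\varepsilon}Z^1_{K\varepsilon}}{Z^0_0Z^1_0}\ge\sum_e\big[f(-\varepsilon)+f(K\varepsilon)\big]=\sum_e\big[f(U^+_e)+f(U^-_e)\big].\tag{5.4}
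$$

Let $d_e$ be the distance from $e$ to the union of $\gamma_1$, $\gamma_2$, $\partial\Lambda$ and the boundary of $\mathcal T$. For large $H$ these curves have total length at most $CJ$, so $\sum_ee^{-cd_e}\le CJ$. Lemma 2.1(2) gives
$$
\log\frac{Z^\uparrow_{U^+}(\gamma_1)}{Z^\uparrow_0(\gamma_1)}\le\sum_ef(U^+_e)+C_K\varepsilon J.\tag{5.5}
$$

For $Z^\downarrow(\gamma_2)$, we first switch on $U^-$ in $\mathcal T$ only. The sum of its absolute values over a unit vertical strip is at most $C_K\varepsilon^{2/3}\le c_0$. So Lemma 2.1(3) applies on both sides of $\gamma_2$. Up to an error $C_K(e^{-cd_e}+\sqrt\varepsilon)$, the edge $e$ is open with probability $\rho_1$ if $e\in A_2$, and with probability $\rho_0$ otherwise.

We have $f(-\varepsilon)\ge-\varepsilon\rho_0$, $f(K\varepsilon)\ge K\varepsilon\rho_1$ and $\sqrt\varepsilon\,|\mathcal T|\le C_Kn$. This first stage thus increases the logarithm by at most
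$$
\sum_{e\in\mathcal T}f(U^-_e)-\Pi(\gamma_1,\gamma_2)+C_K\varepsilon J.
$$
We then switch on $U^-$ outside $\mathcal T$, and use Lemma 2.1(2) as in (5.5). Altogether,
$$
\log\frac{Z^\downarrow_{U^-}(\gamma_2)}{Z^\downarrow_0(\gamma_2)}\le\sum_ef(U^-_e)-\Pi(\gamma_1,\gamma_2)+C_K\varepsilon J.\tag{5.6}
$$
When (5.4)–(5.6) are inserted in (5.3), the terms in $f$ cancel.

**Step 4: the weights at zero field.** It remains to show that
$$
\frac{Z^\uparrow_0(\gamma_1)\,Z^\downarrow_0(\gamma_2)}{Z^0_0\,Z^1_0}\lesssim w(\gamma_1)\,w(\gamma_2).\tag{5.7}
$$
Define $\psi_\Lambda$ like $\psi$, but with the graphs restricted to $\Lambda$ and with $1/4$ replaced by $1/\deg_\Lambda(x)$. It also satisfies (2.6). By (2.5), the logarithm of the left side of (5.7) is
$$
\sum_{e\in\Lambda}\big[\psi_\Lambda(e,A_1)+\psi_\Lambda(e,A_2)-\psi_\Lambda(e,\text{empty})-\psi_\Lambda(e,\text{full})\big].
$$
There are three kinds of edges.

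- Near an edge with $|y|\ge7H/2$, one of $A_1,A_2$ is empty and the other is full. The summand is $O(e^{-cH})$.
- The edges within distance $H$ of the vertical sides contribute $O(H^2)$ in total.
- For all other edges, $\psi_\Lambda=\psi+O(e^{-cH})$.

The sum therefore equals $\sum_{i=1,2}\sum_{z\in\gamma_i}\Psi(z,A_i)+O(H^2+nHe^{-cH})$.

Finally, expand each $e^{\Psi}$ by (2.8). For a corner at distance $d$ from the lines $x=0$ and $x=n$, the admissible marks carry a fraction at least $\max(c,1-Ce^{-cd})$ of the weight. There are $O(H)$ corners per column, so $\exp\sum_{z\in\gamma_i}\Psi(z,A_i)\le e^{CH}w(\gamma_i)$. This proves (5.7).

We have shown that $e^{-m(-\varepsilon)n}\lesssim\Sigma_n$. Since $\Sigma_n$ does not depend on $H$, the proposition follows. ∎

## 6. Decay rate of long and folded contours

Here the field is $0$. Section 6.1 establishes a chessboard estimate for $\phi_0$, and Section 6.2 deduces Proposition 2.2 from it.

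### 6.1. A chessboard estimate

On the torus $(\mathbb Z/N\mathbb Z)^2$, let $\mathbb Q_N$ be the law that gives weight $\sqrt q$ to each contractible loop and weight $2$ to each other loop. There are $O(N)$ loops of the second kind. In the plane, the number of loops is $2k(\omega)+|\omega|-|V|$. So the marginal of $\mathbb Q_N$ on $[0,N-1]^2$ agrees, up to a factor $e^{O(N)}$, with both the free and the wired measure.

The law $\mathbb Q_N$ is reflection positive across lattice lines. To see this, write $\sqrt q=2\cosh\alpha$ with $\alpha$ real. Give each loop a sign $s$. Give each of its corners the weight $e^{\alpha st/4}$, where $t=1,0,-1$ for a right turn, no turn or a left turn. Summing over the signs gives back $\mathbb Q_N$. The number $t$ is one minus the number of open edges touching the corner, so it is invariant under reflections. Given the edges on the two reflection lines and the signs of the segments crossing them, the two halves are therefore independent, with mirror-image laws.

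Tile the plane by closed $R\times R'$ rectangles with lattice sides, and let $N$ be a multiple of $2RR'$. For an event $E$ in one rectangle, let $\widetilde E$ be the event that all its images under successive reflections in the grid lines occur. The chessboard estimate ([FILS], [Bi, Theorem 5.8]) states that, for events $E_b$ in distinct rectangles,
$$
\mathbb Q_N\Big(\bigcap_bE_b\Big)\le\prod_b\mathbb Q_N(\widetilde E_b)^{RR'/N^2}.
$$
Put $\mathfrak z(E)=\limsup_N\mathbb Q_N(\widetilde E)^{RR'/N^2}$.

**Lemma 6.1.** *For finitely many events in distinct rectangles, $\phi_0(\bigcap_bE_b)\le\prod_b\mathfrak z(E_b)$.*

*Proof.* Let $E=\bigcap_bE_b$, and let $D$ be a large multiple of $2RR'$. In the free box of side $N$, consider the $(1+o(1))N^2/D^2$ translates of $E$ by $D\mathbb Z^2$ that are at distance at least $D$ from the boundary. Reveal them in turn, together with the clusters that meet their supports. Require each time that these clusters stay within distance $D/4$ of the support.

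At each stage, the unexplored measure is free on a graph that contains a box of radius $D/2$ around the next support. The next requirement thus holds with probability at least $\phi_0(E)-o_D(1)$. Apply the chessboard estimate to all the translates, take the root of order $N^2/D^2$, and let $N$ and then $D$ tend to infinity. ∎

An *arc* is a piece of a loop that joins two boundary points of a rectangle through its interior.

**Lemma 6.2.**

1. *If $E$ asks that $j$ disjoint arcs join prescribed points of the left side to prescribed points of the right side, then $\mathfrak z(E)\le e^{-j\,m(0)R/2}$.*
2. *If $R'=R$, and $E$ asks that an arc of diameter at least $R/4$ join two prescribed points, then $\mathfrak z(E)\le Ce^{-cR}$.*

*Proof.* (1) On $\widetilde E$, the endpoints of the arcs in neighbouring rectangles match. After cutting the torus open, we get $jN/R'-O(1)$ disjoint curves that cross the box horizontally. Each has an open crossing alongside it, which starts at a prescribed vertex. Open paths cannot cross these curves, so the crossings along every second curve lie in distinct clusters. By (2.3) and (2.1),
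$$
\mathbb Q_N(\widetilde E)\le e^{O(N)}\big(Ne^{-m(0)(N-1)}\big)^{jN/(2R')-O(1)}.
$$

(2) If the two points lie on opposite sides, use (1). Otherwise, on $\widetilde E$ the arcs close up in groups of two or four. This gives at least $N^2/(4R^2)-O(N)$ distinct loops inside the box. They have diameter at least $R/4$ and pass through prescribed points.

Each of these loops is the outer boundary of its own primal or dual cluster, and at least half of them are of the same type. Sum over the types, and apply (2.3) and (1.1) to the primal or to the dual configuration. ∎

### 6.2. Proof of Proposition 2.2 (Long and folded bridges)

Let $\gamma$ be the loop through $(-\frac14,-\frac14)$. We first prove that
$$
\phi_0(|\gamma|\ge L)\le Ce^{-cL},\tag{6.1}
$$
and that, for $L\ge R\ge2$,
$$
\phi_0\big(|\gamma|\le L,\ \gamma\text{ has at least }j\ R\text{-crossings}\big)\le R^2\exp\Big(-\frac{j\,m(0)R}2+CL\frac{\log R}R\Big).\tag{6.2}
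$$

For (6.1), use squares whose side $R$ is a large multiple of $4$. Suppose that $\gamma$ visits $v\ge2$ squares, so that $v\ge|\gamma|/(4R^2)$. There are at most $C^v$ possible sets of visited squares. Pick one corner of $\gamma$ in each.

For one of the $R^2$ translates of the grid, at least $v/4$ of these corners are at distance at least $R/4$ from the grid lines. So at least $v/16$ translated squares contain an arc of diameter at least $R/4$. They are among at most $4v$ candidates. By Lemmas 6.1 and 6.2(2), the probability of visiting $v$ squares is at most $R^2C^v(CR^2e^{-cR})^{v/16}$. Fixing $R$ large gives (6.1).

For (6.2), take $R'=R^2$. For one of the $R^2$ vertical translates of the grid, at most $L/R^2$ crossings meet a horizontal grid line. The other crossings are arcs. List their endpoints in the order of the loop. The list has at most $L/R$ points, and its increments have total length at most $L$. So there are at most $\exp(CL\log R/R)$ such lists. Lemmas 6.1 and 6.2(1) give (6.2).

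We now pass to bridges. Let $\mathcal F$ be a finite family of marked bridges with the same span and the same height. Concatenate $2k$ of its members, reflecting every second one in a vertical line. The vertical extent of the result, boxes included, is bounded independently of $k$. Build a lower bridge in the same way, and close the pair as in (2.9). This gives
$$
w(\mathcal F)^{4k}\le C_{\mathcal F}\;\phi_0(\gamma\text{ is one of the cycles so obtained}),\tag{6.3}
$$
with $C_{\mathcal F}$ independent of $k$.

If all members of $\mathcal F$ have $L$ corners, then (6.1) and $k\to\infty$ give $w(\mathcal F)\le e^{-cL}$. There are $O(L^2)$ possible spans and heights. Given the path, the marks are independent with uniform exponential tails. Hence $\sum_\Gamma w(\Gamma)e^{c'\|\Gamma\|}<\infty$ for small $c'>0$, which proves (1).

For (2), extend the bridges horizontally, with zero marks, until the span is a multiple of $R$. Apply (6.3) and (6.2) for each height. The total weight is at most
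$$
C_{R,\kappa}\,n\exp\Big(-\frac34m(0)n+C\kappa n\frac{\log R}R\Big).
$$
It remains to take $R$ large. ∎

## 7. Renewal structure of the interface

We prove Proposition 2.4 from Propositions 2.2 and 2.3. Section 7.1 reduces it to the following estimate, which is proved in Section 7.2.

**Lemma 7.1 (Mass gap).** *The total weight $I_n$ of the irreducible marked bridges of span $n$ satisfies $I_n\le Ce^{-(\tau+c)n}$.*

### 7.1. Proof of Proposition 2.4 (Renewal structure)

Put $I(z)=\sum_nI_ne^{\tau n}z^n$. The series $\sum_{n\ge0}B_ne^{\tau n}z^n=1/(1-I(z))$ has radius of convergence $1$, and by Lemma 7.1 the radius of $I$ is larger. Hence $I(1)=1$.

Fix a large $\kappa$. On $\{\|\Gamma\|\le\kappa\operatorname{span}(\Gamma)\}$, the size has an exponential moment by Lemma 7.1. On the complement, $e^{\tau\operatorname{span}(\Gamma)}\le e^{\tau\|\Gamma\|/\kappa}$, and Proposition 2.2(1) applies. ∎

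### 7.2. Proof of Lemma 7.1 (Mass gap)

Take $K=1$ in Proposition 2.3 and drop the penalty. By Proposition 2.2(1), for large $\kappa$ and small $\varepsilon$ the bridges with $|\gamma|>\kappa n$ contribute at most $Ce^{-2\tau n}$ to $\sum_\gamma w(\gamma)e^{C_1\varepsilon|\gamma|}$. It follows that $m(-\varepsilon)\ge2\tau-C\varepsilon$. The limit (3.2) was proved directly, and it gives
$$
m(0)\ge2\tau.\tag{7.1}
$$

**Most slabs are simple.** Keep this $\kappa$, and take $R$ from Proposition 2.2(2). We discard three families of marked bridges of span $n$:

- those with $|\gamma|>\kappa n$;
- among the rest, those with at least $3n/(2R)$ $R$-crossings;
- among the rest, those with $\sum_zr_z\mathbf 1_{r_z>M}>n/16$, where $M\ge R$ is a large constant.

Each family has weight at most $Ce^{-(\tau+c)n}$. For the first two, this follows from Proposition 2.2 and (7.1). For the third, apply the exponential Markov inequality to the marks given $\gamma$, and use $B_n\le e^{-\tau n}$. Let $\mathcal F_n$ be the set of irreducible marked bridges that remain.

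Call a slab $iR\le x\le(i+1)R$ *simple* if it is crossed exactly once, it meets no box of radius larger than $M$, and at most $16\kappa M$ corners lie within distance $M$ of it.

Take $\Gamma\in\mathcal F_n$. Each slab in $[0,n]$ is crossed an odd number of times, so at least $3n/(4R)-2$ slabs are crossed once. A box of radius $r\ge R$ meets at most $4r/R$ slabs. Hence each of the other two conditions excludes at most $n/(4R)$ slabs. For large $n$, there are therefore at least $n/(5R)$ simple slabs.

**Inserting cut lines.** Choose $k$ simple slabs. First set to $0$ the marks of all corners within distance $M$ of them. These marks were at most $M$. After this step, no box meets a chosen slab.

Then modify the path at each chosen slab as follows. Take the part of the path up to its first visit to the right side of the slab. Append to it a translate of the part that starts at the last visit to the left side. This repeats the unique crossing and increases the span by $R$. The two parts lie on opposite sides of the junction line. So the new path is a bridge, and the junction is a cut line.

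Corners with nonzero marks see the same profile in their boxes as before. Only $O(k)$ corners have been created or have had their marks changed. The weight is thus multiplied by at least $e^{-Ck}$.

We now count preimages. The original bridge had no cut line, so every cut line of the image lies within distance $2M+R$ of a junction. The image has at most $Ck$ cut lines, and the junctions can be chosen among them in at most $2^{Ck}$ ways. Given the junctions, we recover the path and the chosen slabs by deleting the repeated crossings. The erased marks can be restored in at most $(M+1)^{16\kappa Mk}$ ways. Therefore
$$
\Big(\frac{n}{5Rk}\Big)^k\,w(\mathcal F_n)\le e^{Ck}B_{n+kR}\le e^{Ck}e^{-\tau n}.
$$
Taking $k=\lfloor\eta n\rfloor$ with $\eta>0$ small gives $w(\mathcal F_n)\le Ce^{-(\tau+c)n}$. ∎
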